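\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\rp}{\mathbb R\mathrm P}
\newcommand{\cp}{\mathbb C\mathrm P}
\newcommand{\gs}{\langle s\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}
\title{Free Actions of Finite Groups on $S^2\times S^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the finite groups which act freely and homologically trivially on $S^2\times S^n$ when $n\equiv 7\pmod 8$, and hence those which do so for some $n$. For every $n\ge2$ we determine the nonabelian finite simple groups which act freely on $S^2\times S^n$. In particular, for a prime $p\ge5$ the group $PSL_2(p)$ acts freely on $S^2\times S^{p-2}$, and on no product of two spheres of smaller dimension.
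\end{abstract}

\maketitle

\section{Introduction}

A finite group acts freely on some sphere if and only if its subgroups of order $p^2$ and $2p$ are cyclic for all primes $p$. The two conditions are due to Smith and to Milnor \cite{Mi}, and their sufficiency to Madsen, Thomas and Wall \cite{MTW2}. The next problem is to characterize the finite groups which act freely on a product of two spheres (see \cite{A}), and to find the dimensions which occur.

Such a group has rank at most two \cite{He}. Adem and Smith \cite{AS} constructed free actions of many groups of rank two on finite complexes homotopy equivalent to a product of two spheres. Actions on the manifolds themselves were constructed by Adem, Davis and \"Unl\"u \cite{ADU} for $p$-groups of rank two with $p>3$ and for finite subgroups of $SU(3)$. Hambleton \cite{H1} treated products of two periodic groups, and Hambleton and \"Unl\"u \cite{HU} a family of $p$-groups acting on $S^{2p-1}\times S^{2p-1}$. These results concern particular families of groups. In this paper we take one of the spheres to be $S^2$ and consider all finite groups.

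\smallskip

There are two evident sources of examples. A group acting freely on $S^n$ acts freely on $S^2\times S^n$. Secondly, for $n=2d-1\ge3$ the group $SO(3)$ acts freely on
$$Z_0=SO(3)\times_{SO(2)}S(\mathbb C^d)$$
(compare \cite{O1}). This is the sphere bundle of $d$ copies of $TS^2$, so $Z_0\cong S^2\times S^n$. Our main theorem says that the Sylow subgroups occurring in these examples may be combined in any way.

An action is \emph{homologically trivial} if it is trivial on integral homology. We count $\Z/2\times\Z/2$ as a dihedral group. If $p$ is odd and $G$ has a nontrivial cyclic Sylow $p$-subgroup $P$, we put $t_p=|N_G(P)/C_G(P)|$. Thus $2t_p$ is the $p$-period of $G$.

\begin{theorem}\label{thm:main}
Let $n\equiv7\pmod 8$. A finite group $G$ acts freely and homologically trivially on $S^2\times S^n$ if and only if
\begin{enumerate}
\item its Sylow $2$-subgroups are cyclic, generalized quaternion or dihedral, and
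\item for every odd prime $p$ dividing $|G|$, the Sylow $p$-subgroups are cyclic and $2t_p$ divides $n+1$.
\end{enumerate}
\end{theorem}

This gives the analogue of the theorem of Madsen, Thomas and Wall. Milnor's condition has no counterpart in it.

\begin{corollary}\label{cor:stable}
A finite group acts freely and homologically trivially on $S^2\times S^n$ for some $n\ge2$ if and only if its Sylow subgroups of odd order are cyclic and its Sylow $2$-subgroups are cyclic, generalized quaternion or dihedral.
\end{corollary}

For simple groups we need no assumption on the dimension or on the action in homology.

\begin{theorem}\label{thm:simple}
Let $n\ge2$. A nonabelian finite simple group acts freely on $S^2\times S^n$ if and only if $n$ is odd and the group is $PSL_2(p)$, where $p=5$, or $p\ge7$ is a prime such that $p-1$ divides $n+1$.
\end{theorem}

\begin{corollary}\label{cor:min}
For a prime $p\ge5$, the least dimension of a product of two spheres on which $PSL_2(p)$ acts freely is $p$.
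\end{corollary}

\begin{remark}
The statements refer to actions by homeomorphisms. The actions we construct are smooth for some smooth structure on $S^2\times S^n$, which we do not identify. We do not decide the problem for general $G$ when $n\not\equiv7\pmod8$, nor for actions which are nontrivial in homology. Already for a single sphere, existence in dimensions $8k+3$ depends on units in number fields \cite{Ma,H2}.
\end{remark}

As in \cite{AS}, the orbit space is first constructed as the total space of a spherical fibration. Its base comes from an action of $G$ on $S^2$ up to homotopy. As in \cite{MTW2}, the surgery problem is then reduced to $2$-hyperelementary subgroups. These act on $S^2$ with stabilizers which may violate Milnor's condition, and in that case the fibration cannot be replaced by a sphere bundle with a free action. The main step, Proposition \ref{prop:local}, provides a manifold structure near the offending fibres. A related vanishing of Milnor's obstruction, in the presence of two sign representations, was found in bounded surgery by Hambleton and Pedersen \cite{HP}. We need a compact manifold with prescribed boundary, and obtain it by comparing Reidemeister torsions with those of a nonfree linear action. The use of localization and torsion follows ideas of Madsen \cite{Ma} and of Cappell and Weinberger \cite{CW}.

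In \S2 we derive the necessary conditions and prove two lemmas on actions on homotopy spheres. The Poincar\'e complexes are constructed in \S3, and the local surgery problem is solved in \S4. The theorems are proved in \S5.

\section{Preliminaries}

Unless stated otherwise, $n=2d-1\ge3$ and $m=n+2$. We use without comment that if the Sylow $p$-subgroups of $G$ are cyclic, $p$ odd, then $N_G(Q)/C_G(Q)$ is cyclic of order $t_p$ for every nontrivial $p$-subgroup $Q$. This follows from the Frattini argument.

\subsection{The second Postnikov stage}

\begin{proposition}\label{prop:nec}
Suppose that $G$ acts freely and homologically trivially on $Z=S^2\times S^n$. Then its Sylow $2$-subgroups are cyclic, generalized quaternion or dihedral. For each odd prime $p$ dividing $|G|$ the Sylow $p$-subgroups are cyclic, and $t_p\mid d$ or $t_p=2$.
\end{proposition}

\begin{proof}
Let $x$ generate $H^2(Z)$, and let $k=d_3x\in H^3(G;\Z)$ in the spectral sequence of $Z\to Z/G\to BG$. We have $E_3^{3,2}=H^3(G;\Z)\,x$, and $0=d_3(x^2)=2kx$. Hence $2k=0$.

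Let $H\le G$ satisfy $k|_H=0$. Then $x$ extends to $Z/H$ and gives a map $Z/H\to BH\times\cp^\infty$ with homotopy fibre $S^3\times S^n$. Take coefficients in $\F_p$. The class of $S^3$ transgresses to an element $q=x^2+c_1x+c_2$ with $c_i\in H^{2i}(H)$, which is not a zero divisor. The class of $S^n$ then transgresses to an element
$$r=a+bx\in R=H^*(H;\F_p)[x]/(q),\qquad a\in H^{2d}(H),\quad b\in H^{2d-2}(H).$$
Since $Z/H$ is a manifold, multiplication by $r$ is bijective on $R$ in large degrees. So the dimensions of the groups $H^j(H;\F_p)$ are bounded. Therefore $k$ restricts nontrivially to every subgroup $\Z/p\times\Z/p$. As $2k=0$, the Sylow subgroups of odd order are cyclic.

For an abelian group $B$ we have $H^3(B;\Z)=\mathrm{Hom}(\Lambda^2B,\Q/\Z)$. An alternating form on $(\Z/2)^3$ or on $\Z/4\times\Z/2$ vanishes on some subgroup $(\Z/2)^2$. So $G$ contains neither of these groups. A Sylow $2$-subgroup which is not cyclic or generalized quaternion thus contains a self-centralizing subgroup $(\Z/2)^2$, and is dihedral or semidihedral \cite[III.11.9, III.14.23]{Hu}. Semidihedral groups have $H^3(-;\Z)=0$ and are excluded.

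Finally let $P$ be a Sylow $p$-subgroup, $p$ odd. Take $H=P\rtimes\langle g\rangle$, where $g$ has order prime to $p$ and generates $N_G(P)/C_G(P)$. Then $H^3(H;\Z)=0$, and $H^{2j}(H;\F_p)=0$ unless $t_p\mid j$. If $t_p\nmid d$, then $r=bx$. Since $r$ is not nilpotent, neither is $x$. So $c_1$ or $c_2$ is nonzero, and $t_p=2$.
\end{proof}

\subsection{Finite Swan complexes}

Let $K$ be a finite group and $e\in H^{2d}(K;\Z)$ a periodicity generator. There is a free $K$-complex $\Sigma(e)\simeq S^n$ with Euler class $e$, unique up to oriented $K$-homotopy equivalence. It can be chosen finite if and only if its finiteness obstruction in $\widetilde K_0(\Z K)$ vanishes \cite{Sw1}.

Let $N$ be such a complex, or a closed connected oriented $n$-manifold with a free orientation preserving $K$-action. By obstruction theory, $K$-maps from $N$ to an oriented $K$-space homotopy equivalent to $S^n$ are classified by their degrees, and the degrees fill one residue class modulo $|K|$.

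The following lemma is of the kind used in \cite{MTW2}. We give a proof because we need the specific Euler classes.

\begin{lemma}\label{lem:swan}
Let $K=A\rtimes C$, where $C$ is a cyclic $\ell$-group and $A$ is cyclic of order prime to $\ell$. Suppose that the image $\bar C$ of $C$ in $\mathrm{Aut}(A)$ has order $c$ dividing $d$, and that
$$e|_A=\prod_{j=1}^{d/c}\prod_{g\in\bar C}c_1(\theta_j^g),\qquad e|_C=\prod_{j=1}^{d/c}c_1(\psi_j)^c$$
for faithful characters $\theta_j$ of $A$ and $\psi_j$ of $C$. Then $\Sigma(e)$ can be chosen finite.
\end{lemma}

\begin{proof}
We may assume $k=|C|>1$. Let $\widetilde C$ be cyclic of order $k^2$, mapping onto $C$ with kernel $J$. Let $\widetilde C_0$ be the kernel of its action on $A$. Choose faithful characters $\theta_j'$ of $A$ and $\psi_j'$ of $\widetilde C$ with $k$-th powers $\theta_j$ and $\psi_j$. Put
$$V=\bigoplus_j\Ind_{A\times\widetilde C_0}^{A\rtimes\widetilde C}(\theta_j'\otimes\psi_j').$$
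All elements of prime order lie in $A\times\widetilde C_0$. Hence $A\rtimes\widetilde C$ acts freely on $S(V)$, and $K$ acts freely on $N=S(V)/J$.

Raising the coordinates to the $k$-th power in an eigenbasis for $A$ gives an $A$-map of degree $k^{d-1}$ from $N$ to a linear sphere with Euler class $e|_A$. The same holds for $C$. So there is a $K$-map $N\to\Sigma(e)$ of degree $k^{d-1}$. The class of its algebraic mapping cone $D$ in $\widetilde K_0(\Z K)$ is the finiteness obstruction.

The homology of $D$ consists of finite $\ell$-groups on which $A$ acts trivially. Thus $D\to D\otimes_{\Z A}\Z$ is a quasi-isomorphism, and $D$ is quasi-isomorphic to the inflation of $D|_C$.

Over $C$ we may use the standard cell structures of lens spaces. The chain complexes of $N$ and $\Sigma(e)$ then have one copy of $\Z C$ in each degree $0,\dots,2d-1$. Their differentials in odd degrees agree. In positive even degrees the differential of $N$ is $k$ times that of $\Sigma(e)$. Multiplication by $k^i$ in degrees $2i$ and $2i+1$ is therefore a chain map of degree $k^{d-1}$, and its cone is equivalent to $D|_C$. This cone has a filtration in which each $\Z C/k^i$ occurs in two adjacent degrees. These modules have finite projective dimension over $\Z K$, so $[D]=0$.
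\end{proof}

\subsection{Self-maps of lens spaces}

Let $A$ be cyclic of odd order, acting freely on the sphere of a unitary representation $W$ of dimension $d$. Let $\mathcal M_r$ be the space of $A$-maps $S(W)\to S(W)$ of degree $r\equiv1\pmod{|A|}$. It is connected. It is a space of sections of an $S^n$-bundle over $L=S(W)/A$, so there is an exact sequence
\begin{equation}\label{eq:pi1}
\Z/2=H^n(L;\pi_{n+1}S^n)\longrightarrow\pi_1\mathcal M_r\longrightarrow H^{n-1}(L;\Z)\cong A\longrightarrow0 .
\end{equation}
Postcomposition with a map of degree $r'$ multiplies both outer terms by $r'$.

\begin{lemma}\label{lem:loops}
Let $H=A\rtimes C$, where the finite cyclic group $C$ acts freely on $S^1$ by rotations. Let $W_1$ and $W_2$ be unitary representations of $H$ which extend $W$. Then every $H$-map $S^1\times S(W_1)\to S^1\times S(W_2)$ over $S^1$, of degree one on the fibres, is homotopic through such maps to a diffeomorphism.
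\end{lemma}

\begin{proof}
These maps are the sections of a bundle over the circle $S^1/C$ with fibre $\mathcal M_1$. The unitary maps form a subbundle whose fibre $U_A(W)$ is connected. So it suffices to show that $\pi_1U_A(W)\to\pi_1\mathcal M_1$ is onto.

Let $\lambda$ be the loop which rotates one coordinate of an eigenbasis. The equation $\lambda_t(z)=-z$ cuts out, transversally, the corresponding coordinate circle at $t=-1$. So the image of $\lambda$ in $H^{n-1}(L)$ is dual to a generator of $H_1(L)$. The odd multiple $|A|\lambda$ is nontrivial even as a loop of nonequivariant maps. By \eqref{eq:pi1}, $\lambda$ generates $\pi_1\mathcal M_1$.
\end{proof}

\section{The Poincar\'e Complexes}

We treat two cases together. In each, $\Pi$ is the set of primes whose Sylow subgroups are to act trivially on $S^2$.
\begin{itemize}
\item[(I)] $4\mid d$, the group $G$ satisfies condition (2) of Theorem \ref{thm:main}, and its Sylow $2$-subgroups are cyclic or dihedral. Here $\Pi$ is the set of odd primes dividing $|G|$.
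\item[(II)] $G=PSL_2(p)$ with $p\ge7$ prime, and $t_p=(p-1)/2$ divides $d$. Here $\Pi=\{p\}$.
\end{itemize}
Recall that an $\ell$-hyperelementary group is an extension of a cyclic group of order prime to $\ell$ by an $\ell$-group. In case (II), by Dickson's list of subgroups, a hyperelementary subgroup is either cyclic or dihedral of order prime to $p$, or of the form $\Z/p\rtimes C$ with $C$ acting faithfully.

\subsection{An action on $S^2$ up to homotopy}

Let $B\mathrm{SG}(2d)$ classify oriented $S^n$-fibrations. Suppose that $\mathcal B$ is $BSO(3)$ or $B\mathrm{SG}(2d)$, and that $H^j(Y;\Q)=0$ for $j>2$. Then
\begin{equation}\label{eq:glue}
[Y,\mathcal B]\cong\prod_\ell\,[Y,\mathcal B^\wedge_\ell].
\end{equation}
Indeed, the fibre of $\mathcal B\to\prod_\ell\mathcal B^\wedge_\ell$ has a single homotopy group, which is rational and lies in degree at least $3$. Moreover $[-,\mathcal B_\ell^\wedge]$ takes mod $\ell$ homology equivalences to bijections.

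\begin{lemma}\label{lem:rho}
There is a map $\rho\colon BG\to BSO(3)$ with the following property. For every hyperelementary $H\le G$, the restriction $\rho|_{BH}$ is induced by a homomorphism $H\to SO(3)$ whose kernel is a Hall $\Pi$-subgroup of $H$.
\end{lemma}

\begin{proof}
We use \eqref{eq:glue}. At the primes in $\Pi$, and at those not dividing $|G|$, take the constant map. For any other odd prime $\ell$ we are in case (II), and the normalizer $N$ of a Sylow $\ell$-subgroup is dihedral. The map $BN\to BG$ is a mod $\ell$ homology equivalence, and we use an embedding $N\subset SO(3)$.

Let $P$ be a Sylow $2$-subgroup. If $P$ is cyclic, then $G$ retracts onto $P$, and at the prime $2$ we use $G\to P\subset SO(3)$.

If $P$ is dihedral, the poset of nontrivial elementary abelian $2$-subgroups of $G$ is a graph $\mathcal A$. By a theorem of Brown, $\mathcal A_{hG}\to BG$ is a mod $2$ homology equivalence (see \cite{Dw}). The vertex stabilizers are the groups $C_G(s)$, for involutions $s$, and $N_G(V)$, for $V\cong(\Z/2)^2$. By Frobenius' theorem $C_G(s)$ has a normal $2$-complement, with dihedral quotient. The quotient of $N_G(V)$ by its largest normal subgroup of odd order is $V$, the dihedral group $D_8$ of order $8$, $A_4$ or $S_4$. Embed these quotients in $SO(3)$. On an edge stabilizer, the two resulting homomorphisms factor through faithful representations of $V$ or of $D_8$, and are therefore conjugate. This defines a map $\mathcal A_{hG}\to BSO(3)$, which we use at the prime $2$. Since $P$ fixes a vertex, the restriction to $BP$ comes from a faithful representation.

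A hyperelementary group $H$ has a normal $2$-complement, so it has the mod $2$ homology of its Sylow $2$-subgroup. This proves the lemma in case (I). In case (II), the quotient of $H$ by its Sylow $p$-subgroup is cyclic or dihedral. It has a faithful representation in $SO(3)$ with the prescribed restrictions to its Sylow subgroups. For odd $\ell\ne p$, this representation agrees with the one used at $\ell$ on a subgroup $\Z/\ell^a$ or $\Z/\ell^a\rtimes\Z/2$ carrying the mod $\ell$ homology of $H$. So it induces $\rho|_{BH}$.
\end{proof}

\subsection{The spherical fibration}

Let $Y\to BG$ be the $S^2$-bundle classified by $\rho$, and let $T$ be its vertical tangent bundle, a complex line bundle.

For $p\in\Pi$ let $P$ be a Sylow $p$-subgroup. Induce to $N_G(P)$ a one-dimensional representation of $C_G(P)$ which is faithful on $P$, and take $d/t_p$ copies. Since $BN_G(P)\to BG$ is a mod $p$ homology equivalence, this gives a map $BG\to B\mathrm{SG}(2d)^\wedge_p$.

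By \eqref{eq:glue} there is an oriented $S^n$-fibration $X\to Y$ which is pulled back from these maps at the primes in $\Pi$, and which is the sphere bundle of $dT$ at all other primes. We have $\pi_1X=G$. The fibration is trivial over the fibre $S^2$. Thus $\widetilde X\simeq S^2\times S^n$, and $G$ acts trivially on its homology. Let $X_H\to Y_H$ denote the coverings belonging to a subgroup $H$. Applying \eqref{eq:glue} again, we find for hyperelementary $H$:
\begin{equation}\label{eq:linear}
X_H\simeq
\begin{cases}
Z_0/H&\text{if $|H|$ is prime to $\Pi$},\\
S^2\times(\text{a lens space})&\text{if $H$ is a cyclic $\Pi$-group}.
\end{cases}
\end{equation}

Let $H$ be hyperelementary, acting on $S^2$ as in Lemma \ref{lem:rho}, and let $K$ be the stabilizer of a point. The Sylow subgroups of $K$ are cyclic. Let $e_K$ be the Euler class of the fibration over $BK$. On a Sylow $p$-subgroup of $K$ it restricts to $\epsilon_py^d$, where $y$ is a generator of $H^2$ and
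$$\epsilon_p=(-1)^{(t_p-1)d/t_p}\ \text{ for }p\in\Pi,\qquad \epsilon_p=1\ \text{ for }p\notin\Pi .$$
The sign comes from the product of the elements of a cyclic group of order $t_p$.

\begin{proposition}\label{prop:finite}
All the complexes $\Sigma(e_K)$ can be chosen finite, and $X$ is homotopy equivalent to a finite Poincar\'e complex of dimension $m$.
\end{proposition}

\begin{proof}
Write $K=A\rtimes C$ as in Lemma \ref{lem:swan}. We may assume $c>1$. Let $c_p$ be the order of the action of $C$ on the $p$-part $A_p$ of $A$. If $c_p>1$, then $p\in\Pi$ and $c_p\mid t_p\mid d$. So $c=\max c_p$ divides $d$. The classes allowed in Lemma \ref{lem:swan} restrict on $A_p$ to $\delta_pa^cy^d$, where $a$ is an arbitrary unit and $\delta_p=(-1)^{(c_p-1)d/c_p}$. We must show that $\epsilon_p\delta_p$ is a $c$-th power modulo $|A_p|$, and that $\epsilon_\ell$ is a $c$-th power modulo $|C|$. This is clear for odd $\ell$.

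Let $\ell=2$. Then $\epsilon_\ell=1$, and $\delta_p=-1$ implies $\epsilon_p=-1$. So assume $\epsilon_p=-1$, in which case $d/t_p$ is odd. If $d/c$ is even, then $2c\mid t_p\mid p-1$, and $-1$ is a $c$-th power. If $d/c$ is odd we claim that $c_p=c$, so that $\delta_p=-1$.

In case (II) the claim holds because $A=A_p$. In case (I) we have $4\mid t_p$. A Sylow $2$-subgroup $C'\supset C$ of $N=N_G(A_p)$ therefore has a quotient $\Z/4$, and is cyclic. So all Sylow subgroups of $N$ are cyclic, and $[N,N]$ is cyclic. Choose $p'$ with $c_{p'}=c$. Then $A_{p'}\subset[N,N]$ is normal in $N$, and $C'$ acts on it through a group of order $c\,[C':C]$. This order divides $d$, so $C'=C$. Hence $c_p$ is the $2$-part of $t_p$, which is $c$.

This proves the first statement. For hyperelementary $H$, an $H$-triangulation of $S^2$ builds $X_H$ from finitely many pieces $D^i\times\Sigma(e_K)/K$. So $X_H$ is homotopy finite. Applied to the Sylow subgroups, this shows that $X$ is finitely dominated. Its finiteness obstruction vanishes because $\widetilde K_0(\Z G)$ is detected on hyperelementary subgroups \cite{Sw2}. Poincar\'e duality holds for $X$ because it holds for the finite covering $\widetilde X$.
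\end{proof}

\section{The Local Surgery Problem}

In this section $4\mid d$, so that $m\equiv1\pmod4$. Let $H=A\rtimes\gs$, where $A$ is cyclic of odd order and $s$ has order $2$. Let $W$ be a unitary representation of $H$ of dimension $d$. We assume that $W$ has a basis of eigenvectors for $A$, with faithful characters, which is permuted freely by $s$. Let $\Sigma\simeq S^n$ be a finite free $H$-complex whose Euler class agrees with that of $W$ on $A$. Let $H$ act on $D^2$ through $s\mapsto-1$.

The action of $H$ on $E_0=D^2\times S(W)$ is not free, but it is free on the boundary. Put $B=\partial E_0/H$.

\begin{proposition}\label{prop:local}
Let $\phi\colon S^1\times S(W)\to S^1\times\Sigma$ be an $H$-map over $S^1$, of degree one on the fibres. There is a compact smooth manifold $N$ with boundary $B$ such that $\phi/H$ extends to a homotopy equivalence $N\to(D^2\times\Sigma)/H$.
\end{proposition}

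The proof compares $D^2\times\Sigma$ with $E_0$ after inverting $2$. We prepare it with three lemmas.

\subsection{Inverting $2$}

Put $\Lambda=\Z[\frac12]H$. Let $U\subset K_1(\Lambda)$ be generated by $SK_1(\Lambda)$, the elements of odd order, and the image of $K_1(\Z[\frac12]\gs)$. It contains $\pm H$. Over $\Lambda$ we identify quadratic and symmetric $L$-groups. We localize all $L$-groups at $2$, which does not change the finite $2$-group $L_m^s(\Z H)$.

The group $\gs$ is a retract of $H$, so its $L$-groups split off from those of $H$. We write $\bar L$ for the complementary summand.

\begin{lemma}\label{lem:inj}
The map $\bar L_m^s(\Z H)\to\bar L_m^U(\Lambda)$ is injective.
\end{lemma}

\begin{proof}
We use Wall's round groups $L^{\mathrm S}$, with torsions in $SK_1$, and $L^{\mathrm K}$, with arbitrary torsions; see \cite{W2,HT}. By the Rothenberg sequences, the groups in the statement differ from the groups $L^{\mathrm S}$ by terms which are the same for $H$ and for $\gs$. So the summands $\bar L$ agree. The arithmetic square gives an exact sequence
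$$L^{\mathrm S}_{2}(\hat\Z_2H\to\hat\Q_2H)\longrightarrow L^{\mathrm S}_1(\Z H)\longrightarrow L^{\mathrm S}_1(\Lambda).$$
The principal block of $\hat\Z_2H$ is $\hat\Z_2\gs$. It suffices to show that the other blocks contribute zero to the first group. Each block has the form $R[\Z/2]$ or $M_2(R)$, with $R$ unramified over $\hat\Z_2$. Let $F$ be the field of fractions of $R$.

Two blocks interchanged by the involution contribute zero. Suppose that the involution preserves a block and is nontrivial on $R$. The groups $L^{\mathrm K}_*$ of the block vanish, by reduction modulo the radical. The Tate cohomology of its $K_1$ vanishes, because $R$ is unramified over the fixed ring. So its groups $L^{\mathrm S}_*$ vanish. The same is true of a local field with nontrivial involution, and the contribution is zero.

The remaining nonprincipal blocks come from the real two-dimensional representations of dihedral quotients of $H$. They are Morita equivalent to $R$ with the trivial involution. Here $L_2^{\mathrm K}(F)=0$. The map $L_1^{\mathrm K}(R)\to L_1^{\mathrm K}(F)$ is an isomorphism of groups of order $2$, each generated by the flip of a hyperbolic plane. Hence $L_2^{\mathrm K}(R\to F)=0$. Since $\hat H^3(\Z/2;F^\times/R^\times)=\hat H^3(\Z/2;\Z)=0$, the relative Rothenberg sequence gives $L_2^{\mathrm S}(R\to F)=0$.
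\end{proof}

\subsection{Signatures of nonfree actions}

Let $Z$ be a finite $H$-complex on which $A$ acts freely. Its stabilizers have order at most $2$. So its chain modules over $\Lambda$ are induced from projective $\Z[\frac12]\gs$-modules.

Call $Z$ \emph{balanced} if the fixed set $Z^s$ has Euler characteristic zero. Then the nonfree cells of even and of odd dimension form isomorphic $H$-sets. After adding elementary complexes induced from $\gs$, the chain complex becomes free, with a basis which is well defined modulo $U$. Subdivision and Poincar\'e duality for manifolds have torsion in $U$, since they are computed cell by cell over the stabilizers.

Let $Z$ be a closed oriented smooth $m$-manifold on which $H$ acts preserving the orientation and $A$ acts freely. The components of $Z^s$ have odd dimension, so $Z$ is balanced. Its symmetric signature \cite{R} thus has a component $\bar\sigma(Z)\in\bar L_m^U(\Lambda)$.

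\begin{lemma}\label{lem:closed}
For every such manifold, $\bar\sigma(Z)=0$.
\end{lemma}

\begin{proof}
This is clear if $Z$ is induced from an $\gs$-manifold. Next, $\bar\sigma$ is invariant under bordisms of such actions. Indeed, a bordism can be made balanced by adding components $H\times_{\gs}(S\times D^{m-1})$, where $S$ is a disc or a pair of pants and $s=-1$ on $D^{m-1}$. The new boundary components are induced.

It remains to see that induction from $\gs$ to $H$ is an isomorphism on these bordism groups after localization at $2$. Compare the Conner--Floyd sequences. On free actions induction is $\Omega_*(B\gs)\to\Omega_*(BH)$, which is a $2$-local isomorphism. The fixed point data for $H$ are the fixed point data for $\gs$ together with a map of the fixed set to $BC_A(s)$. Since $C_A(s)$ has odd order, induction is a $2$-local isomorphism on these as well. The five lemma finishes the proof.
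\end{proof}

\subsection{The torsion}

Let $q>1$ be a power of $2$ with $q\equiv1\pmod{|A|}$. Raising the coordinates to the $q$-th power gives an $H$-map $h\colon S(W)\to S(W)$ of degree $q^d$. There is also an $H$-map $g\colon\Sigma\to S(W)$ of degree $q^d$, because there are $A$-maps of degree one and $\gs$-maps of degree zero. Both $g$ and $h$ are chain equivalences over $\Lambda$. Let $\tau\in K_1(\Lambda)/U$ be the torsion of $h^{-1}g$.

\begin{lemma}\label{lem:torsion}
Some odd power of $\tau$ has the form $uv\bar v$, with $u\in K_1(\Z H)$ and $v\in K_1(\Lambda)$.
\end{lemma}

\begin{proof}
Use equivariant bijections between even and odd cells to lift $\tau$ to $K_1(\Lambda)$. As $h^{-1}g$ has degree one, $\tau$ is rationally the quotient of the Reidemeister torsions of $S(W)$ and $\Sigma$, formed with the standard homology bases. We compute its $2$-adic valuation at each irreducible character $\chi$ of $H$. For this we take chains with coefficients in a $2$-adic lattice for $\chi$, modulo torsion, and compare the orders of the torsion in homology.

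The group $A$ acts trivially on the homology of both spheres, and $C_A(s)$ acts trivially on the homology of $S(W)^s$. So if $\chi$ is nontrivial on $A$, both complexes are acyclic and the valuation is zero.

For the trivial character and the sign character we may replace $H$ by $\gs$, by the transfer. We have $\Sigma/s\simeq\rp^{2d-1}$ and $S(W)/s=S^{d-1}*\rp^{d-1}$. In both, the fundamental class of the sphere maps to twice a generator. With trivial coefficients the torsion lies in odd degrees, and has total order $2^{d-1}$ and $2^{d/2-1}$ respectively. With twisted coefficients, relative to the fixed set, the homology lies in even degrees, and has total order $2^d$ and $2^{d/2}$ respectively. So the two valuations of $\tau$ are $\pm(d/2,-d/2)$.

Let $a$ generate $A$. Then $1+a$ is a unit of $\Lambda$, and $\nu=(1+a)(1+sas)$ is a central unit. Put
$$w=\Bigl(\frac{1-s}2+\frac{1+s}2\,\nu\Bigr)(1+a)^{-1}\in\Lambda^\times .$$
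Both $w$ and $\bar w$ have valuations $(1,-1)$ at the trivial and the sign character. They have valuation zero at all other characters, since $1+\zeta$ is a unit for every root of unity $\zeta\ne1$ of odd order. So for a suitable $v=w^{\pm d/4}$ all valuations of $\tau(v\bar v)^{-1}$ vanish.

Among the elements of $K_1(\hat\Q_2H)$ with vanishing valuations, the image of $K_1(\hat\Z_2H)$ has odd index. The quotient is trivial for a block $M_2(R)$, and is $(R/2R)^\times$ for a block $R[\Z/2]$. By the localization sequence, an odd power of $\tau(v\bar v)^{-1}$ comes from $K_1(\Z H)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By Lemma \ref{lem:loops}, any two choices of $\phi$ differ up to homotopy by a diffeomorphism of $B$. So we are free to change $\phi$. The maps $(1\times g)\phi$ and $1\times h$ over $S^1$ differ by an element of $\pi_1\mathcal M_{q^d}$. In \eqref{eq:pi1} we can kill its image in $A$ by changing $\phi$. We then kill the element itself by composing both $g$ and $h$ with $h$, which replaces $q$ by $q^2$. So we may assume
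$$(1\times g)\phi\simeq1\times h .$$

Let $E$ be the mapping cylinder of $\phi\colon\partial E_0\to D^2\times\Sigma$. Then $(E/H,B)$ is a finite Poincar\'e pair. Since the Sylow subgroups of $H$ are cyclic, $SK_1(\Z H)=0$, and $\Wh(H)$ is torsion free with trivial involution \cite{O2}. In odd dimensions the torsion of the duality map is the negative of its conjugate, so it vanishes. The pair is therefore simple.

By Lemma \ref{lem:loops}, the coverings $E/A$ and $E/s$ are homotopy equivalent, relative to their boundaries, to smooth manifolds. They have coprime degrees. By the transfer in the cohomology theory given by $\mathrm{G/O}$, there is a smooth degree one normal map $N_0\to E/H$ which is the identity on $B$. Let $\theta\in L_m^s(\Z H)$ be its surgery obstruction, and let $\widetilde N_0$ be the induced $H$-covering.

The image of $\theta$ in $\bar L_m^U(\Lambda)$ is
$$\bar\sigma(\widetilde N_0\cup-E)=\bar\sigma(\widetilde N_0\cup-E_0)-\bar\sigma(E\cup-E_0)=-\bar\sigma(E\cup-E_0),$$
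by additivity and Lemma \ref{lem:closed}. The homotopy above gives $H$-maps
$$E\cup-E_0\xrightarrow{\ g\cup h\ }E_0\cup-E_0\xleftarrow{\ h\cup h\ }E_0\cup-E_0 .$$
They are chain equivalences over $\Lambda$ and have the same degree. Together they give an equivalence of symmetric Poincar\'e complexes, whose torsion is $\tau$ by the sum formula. Also $\bar\sigma(E_0\cup-E_0)=0$ by Lemma \ref{lem:closed}. Hence $\bar\sigma(E\cup-E_0)$ is the image of $[\tau]$ under the Rothenberg map
$$\partial\colon\hat H^{m+1}(\Z/2;K_1(\Lambda)/U)\longrightarrow\bar L_m^U(\Lambda).$$

Since $m+1$ is even, the Tate group consists of the self-conjugate elements modulo those of the form $v\bar v$. It has exponent $2$. By Lemma \ref{lem:torsion}, $[\tau]$ is the image of a class $[u]\in\hat H^{m+1}(\Z/2;\Wh(H))$. By Lemma \ref{lem:inj}, the element $\theta+\partial[u]$ of $L_m^s(\Z H)$ comes from $L_1^s(\Z\gs)=0$. Thus $\theta$ vanishes in $L_m^h(\Z H)$, and surgery relative to $B$ gives the required manifold $N$.
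\end{proof}

\section{Proof of the Theorems}

Let $G$ and $X$ be as in \S3.

\begin{lemma}\label{lem:hyper}
For every $2$-hyperelementary subgroup $H$ of $G$, the space $X_H$ is homotopy equivalent to a closed manifold.
\end{lemma}

\begin{proof}
Write $H=A\rtimes P$, with $A$ cyclic of odd order and $P$ a $2$-group. By \eqref{eq:linear} we may assume that $A$ is a nontrivial $\Pi$-group and that $P\neq1$. Then $d$ is even. In case (II) this holds because $|P|$ divides $t_p$.

Suppose first that $P$ is cyclic. A complex $SO(2)$-vector bundle over $S^2$ is determined by the representations at the two poles. So $T\oplus\bar T$ is the product of $S^2$ with a representation, and the same holds for the real bundle $dT$. By \eqref{eq:glue} the fibration $X_H\to Y_H$ is pulled back from $BH$. Thus $X_H\simeq(S^2\times\Sigma)/H$, where $\Sigma$ is finite by Proposition \ref{prop:finite}. This is the boundary of the finite Poincar\'e pair $(D^3\times\Sigma)/H$, which has the same fundamental group. The Sylow coverings of the pair are homotopy equivalent to smooth manifolds, so the pair is the target of a degree one normal map. The $\pi$--$\pi$ theorem \cite{W1} finishes this case.

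Now let $P$ be dihedral, so that we are in case (I). For $p$ dividing $|A|$, the Sylow $2$-subgroups of $N_G(A_p)$ are dihedral. Hence $4\nmid t_p$ and $\epsilon_p=1$. The Euler class on $A$ is therefore $c_1(\theta)^d$ for a faithful character $\theta$. The action of $P$ on $A$ factors through $V=P/[P,P]\cong(\Z/2)^2$. Let $W$ be the sum of $d/4$ copies of $\Ind_A^{A\rtimes V}\theta$. The product of the elements of $V$ is trivial, so $W$ also has Euler class $c_1(\theta)^d$ on $A$.

The action of $P$ on $S^2$ has three singular orbits. Their stabilizers $C_1,C_2,C_3$ are cyclic, and each has an image of order $2$ in $V$. Let $S_0\subset S^2$ be the complement of small invariant open discs around these orbits. The quotient $S_0/P$ is homotopy equivalent to a graph, and $\mathcal M_1$ is connected. So the part of $X_H$ over $S_0$ is equivalent to the manifold $(S_0\times S(W))/H$. The space $X_H$ is obtained from it by attaching three pieces $(D^2\times\Sigma_i)/H_i$, where $H_i=A\rtimes C_i$ and $\Sigma_i$ is finite. The attaching maps come from $H_i$-maps $\phi_i\colon S^1\times S(W)\to S^1\times\Sigma_i$ over $S^1$, of degree one on the fibres.

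If $|C_i|=2$, Proposition \ref{prop:local} replaces the $i$-th piece by a manifold. If $|C_i|\ge4$, let $\chi$ be the character by which $C_i$ acts on $D^2$. Then $H_i$ acts freely on $S(W\otimes\chi)$, because the involution of $C_i$ acts as $-1$. The Euler class of $W\otimes\chi$ on $C_i$ is
$$(1+|C_i|/2)^{d/2}c_1(\chi)^d=c_1(\chi)^d ,$$
since $d/2$ is even. So we may take $\Sigma_i=S(W\otimes\chi)$. By Lemma \ref{lem:loops}, $\phi_i$ is then homotopic to a diffeomorphism.
\end{proof}

\begin{proposition}\label{prop:exist}
In cases \textup{(I)} and \textup{(II)}, $G$ acts freely, smoothly and homologically trivially on a manifold homeomorphic to $S^2\times S^n$.
\end{proposition}

\begin{proof}
By \eqref{eq:linear}, the Sylow coverings of the finite Poincar\'e complex $X$ are homotopy equivalent to smooth manifolds. By the transfer there is a smooth degree one normal map $f\colon M\to X$. Let $f_H$ denote its covering over $X_H$. Dress induction \cite{Dr}, in the form of \cite[\S1]{H1}, gives
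$$\sigma(f)=\sum_Ha_H\Ind_H^G\sigma(f_H)\in L_m^h(\Z G),\qquad a_H\in\Z_{(2)},$$
where $H$ runs over the $2$-hyperelementary subgroups.

By Lemma \ref{lem:hyper}, each $f_H$ is a normal map of closed oriented manifolds. By \cite[Theorem A]{HMTW}, the obstruction of such a map lies in the image of a natural homomorphism $\kappa_j\colon H_j(H;\Z/2)\to L_m^h(\Z H)$. Here $j=3$ for $m\equiv1$, and $j=1$ for $m\equiv3\pmod4$. Hence $\sigma(f)$ lies in $\kappa_j(H_j(G;\Z/2))$.

If $j=3$, this subgroup comes from $L_1^h(\Z P)$, where $P$ is a Sylow $2$-subgroup. That group is zero for $P$ cyclic or dihedral \cite{HM,HT}. If $j=1$, we are in case (II) and $H_1(G;\Z/2)=0$. So $\sigma(f)=0$, and $X$ is homotopy equivalent to a closed smooth manifold.

Its universal covering is homotopy equivalent to $S^2\times S^n$. For odd $n$ the topological structure set of $S^2\times S^n$ is $L_2(\Z)=\Z/2$. The nontrivial element is represented by a fibrewise self-equivalence, since $\pi_2\mathrm{SG}(2d)\to\pi_2^s$ is onto. So the universal covering is homeomorphic to $S^2\times S^n$.
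\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The conditions are necessary by Proposition \ref{prop:nec}. If the Sylow $2$-subgroups are cyclic or dihedral, they are sufficient by Proposition \ref{prop:exist}.

If the Sylow $2$-subgroups are generalized quaternion, $G$ has periodic cohomology, with period $2d_0$ dividing $2d$. It has a unique involution by the Suzuki--Zassenhaus classification. By \cite{MTW3}, $G$ acts freely and smoothly on $S^{2d-1}$ whenever $d$ is a multiple of its Artin exponent. This exponent is $d_0$ or $2d_0$, and the second value occurs only when $d_0\equiv2\pmod4$. Since $4\mid d$, the group $G$ acts freely on $S^n$, and hence freely and homologically trivially on $S^2\times S^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
For even $n$ only the trivial group acts in this way, by the Lefschetz theorem. For odd $n$ apply Proposition \ref{prop:nec}. Conversely, apply Theorem \ref{thm:main} with $d$ divisible by $4$ and by all $t_p$.
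\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
For even $n$ the order of the group would divide the Euler characteristic $4$. So $n$ is odd, and the action of a nonabelian simple group is homologically trivial. Its Sylow subgroups are as in Proposition \ref{prop:nec}. By Suzuki's theorem \cite{Su}, such a simple group is $PSL_2(p)$ for a prime $p\ge5$. Here $t_p=(p-1)/2$, so Proposition \ref{prop:nec} gives $p=5$ or $(p-1)\mid(n+1)$.

Conversely, $PSL_2(5)\cong A_5\subset SO(3)$ acts freely on $Z_0$ for every odd $n\geq3$. For $p\ge7$ apply case (II) of Proposition \ref{prop:exist}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
By Theorem \ref{thm:simple}, $G=PSL_2(p)$ acts freely on $S^2\times S^{p-2}$. Suppose that it acts freely on $S^a\times S^b$, with $a\le b$ and $a+b<p$. Since $G$ is perfect, the action is homologically trivial. Since $G$ is not periodic, $a\ne0$. If $a=1$, then $H^2(G;\Z)=0$ shows that the action lifts to $\mathbb R\times S^b$, which is impossible for the same reason.

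So $2\le a\le b\le p-3$. We have $H^j(G;\Z_{(p)})=0$ for $0<j<p-1$. Hence both generators survive in the $p$-local spectral sequence of the covering, which therefore collapses. Then $H^*(G;\Z_{(p)})$ injects into the cohomology of the orbit manifold, a contradiction.
\end{proof}

\end{document}
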